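\documentclass{amsproc}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hb}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A trichotomy for complete hyperk\"ahler metrics on integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The construction of Gaiotto, Moore and Neitzke is meant to produce complete hyperk\"ahler metrics on the total spaces $\M$ of complex integrable systems $\M\to\B$. Over a one-dimensional base, the known noncompact examples have volume growth $r^2$, $r^{4/3}$ or $r$. We prove that this trichotomy holds in every dimension. If the system is algebraic and indecomposable, with affine base of dimension $n$, then every compatible complete hyperk\"ahler metric on $\M$ has volume growth $r^{2n}$, $r^{4n/3}$ or $r^n$. Nothing is assumed about the curvature or the asymptotics of the metric. The case that occurs can be read from the periods along any single algebraic arc going to infinity in the regular part of $\B$. The three cases are those expected of field theories in four, five and six dimensions. The proof combines Hodge theory, the minimal model program and a concentration inequality on the torus fibers.
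\end{abstract}

\maketitle

\section{Introduction}

Many complete hyperk\"ahler manifolds are total spaces of complex integrable systems, moduli spaces of Higgs bundles being the standard examples. Physics offers a reason for this. An $\mathcal N=2$ field theory in four dimensions determines an integrable system $\pi:\M\to\B$, and compactifying the theory on a circle should put a hyperk\"ahler metric on $\M$ \cite{SW}.

Gaiotto, Moore and Neitzke \cite{GMN} proposed to compute this metric from data on $\B$ by solving a Riemann-Hilbert problem. Garza \cite{Garza} studied their proposal for the Ooguri-Vafa and Pentagon systems. He concentrated on the extension across singular fibers, without which the metric cannot be complete. Fredrickson and Zimet \cite{FZ} constructed more general local models. We approach completeness from the other side: which integrable systems can carry a complete metric, and what does such a metric look like at large distances?

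When $n=\dim_\C\B$ is $1$, Hein \cite{Hein} constructed complete metrics on the complement of a fiber in a rational elliptic surface. Their volume growth is $r^2$ (types ALG and ALG$^*$), $r^{4/3}$ (type ALH$^*$) or $r$ (type ALH). Sun and Zhang \cite{SZ}, following Chen and Chen \cite{CC}, showed that non-flat hyperk\"ahler four-manifolds with square integrable curvature have no other ends of less than cubic growth. For $n>1$ the results we know of concern particular metrics. Hitchin's metric approaches the semiflat metric along regular rays \cite{Fr,Mo}, and Cao \cite{Cao} deduced the asymptotic volume of its balls for Higgs bundles of rank two. Asymptotic metrics for periodic and doubly periodic monopoles are derived in \cite{CK,ChCr}.

We show that the list $r^2,r^{4/3},r$ persists in every dimension, raised to the power $n$. This holds for every complete metric on every indecomposable algebraic system. In particular the three behaviors cannot be mixed: an indecomposable system that resembles ALG in one direction and ALH in another has no complete hyperk\"ahler metric. In physical language, an indecomposable complete Coulomb branch behaves entirely like that of a theory in four dimensions, in five dimensions on a circle, or in six dimensions on a torus.

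There are two difficulties. The first is that an arbitrary complete metric need not be close to a semiflat one, so distances in $\M$ and in $\B$ are not known to be related. We connect them by showing that the distance function of $\M$ is concentrated near its mean on each torus fiber. The second is to exclude mixed behavior. The periods determine a polar divisor and a degeneracy divisor on a compactification of $\B$. If their sum is big, the Hamiltonians have polynomial growth. If it is not, the minimal model program supplies many complete curves avoiding both divisors, and a Bochner argument applies along these curves. Our results are a priori statements about complete metrics; we do not construct new ones.

In Section \ref{data} we describe the integrable systems and state the results. Section \ref{base} studies the base near infinity. Section \ref{total} contains the estimates that hold for any complete metric on the total space. Section \ref{four} treats the four-dimensional case, and Section \ref{log} the other two.

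\section{Integrable Systems Data}\label{data}

By an \emph{algebraic integrable system} of rank $n\ge1$ we mean the following data:
\begin{itemize}
\item a smooth quasi-projective variety $\M$ of complex dimension $2n$, with an algebraic symplectic form $\omega_+$;
\item a projective surjection $\pi:\M\to\B$ with connected fibers onto a normal affine variety of dimension $n$, whose general fiber is Lagrangian.
\end{itemize}
The singular fibers are arbitrary. Fix an ample class on $\M$, and a smooth dense Zariski open set $\B'\subset\B$ over which $\pi$ is smooth. The fibers $\M_b$, $b\in\B'$, are polarized complex tori. Let $\Gamma$ be the local system of their first homology groups and $\Hb\subset\Gamma^*\otimes\C$ the bundle of their holomorphic 1-forms. Contraction with $\omega_+$ is an isomorphism $dZ:T\B'\to\Hb$, whose components $dZ_\gamma$ are closed. In a real symplectic basis,
\begin{equation}\label{periods}
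dZ=(da,\tau\,da),\qquad \tau=\tau^T,\qquad \im\tau>0,\qquad d\tau\wedge da=0,
\end{equation}
where $a$ takes values in $\C^n$. The \emph{special K\"ahler metric} on $\B'$ is $|v|^2=da(v)^*\im\tau\,da(v)$ (see \cite{Freed}). Its bisectional curvature is nonnegative, being a positive multiple of the squared norm of $(\partial_v\tau)\,da(v')$ (see \cite{Freed,Lu}). Hence a holomorphic 1-form $\xi$ satisfies
\begin{equation}\label{bochner}
\log|\xi|\ \text{ is plurisubharmonic},\qquad \partial_v\overline\partial_v|\xi|^2\ge|\nabla_v\xi|^2 .
\end{equation}

We call the system \emph{indecomposable} if $T\B'$ has no parallel complex subbundle other than $0$ and itself. Shrinking $\B'$ does not affect this condition. It holds whenever the monodromy acts irreducibly on $\Gamma\otimes\R$, since by the curvature formula a parallel splitting of $T\B'$ gives a flat splitting of $\Gamma\otimes\R$.

A hyperk\"ahler metric $g$ on $\M$ is \emph{compatible} if $\omega_+$ is its holomorphic symplectic form for the given complex structure. The corresponding K\"ahler form $\omega_3$ may lie in any class.

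\subsection{Statement of Results}

An \emph{arc at infinity} is a punctured branch of an algebraic curve in $\B'$ that leaves every compact subset of $\B$. Let $z$ be a parameter at the puncture, and consider the special K\"ahler length of a radial segment that starts at a fixed point and ends on $|z|=e^{-s}$. The arc has
\begin{itemize}
\item \emph{type 4} if this length grows exponentially in $s$;
\item \emph{type 5} if it is comparable to $s^{3/2}$;
\item \emph{type 6} if it is comparable to $s$.
\end{itemize}
By \eqref{model} below, the only other possibility is finite length. The type does not involve $g$. After a base change, $dZ$ has a pole of order at least two in type 4. It has a simple pole in types 5 and 6, and the residue is invariant under the local monodromy exactly in type 6.

\begin{theorem}\label{arcs}
If an indecomposable algebraic integrable system carries a compatible complete hyperk\"ahler metric, then all its arcs at infinity have one and the same type, 4, 5 or 6.
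\end{theorem}

We call this the type of the system. Choose generators $h_1,\dots,h_N$ of the ring $\C[\B]$ of Hamiltonians. Let $\rho$ be the distance in $(\M,g)$ from a point $o$, let $B_r=\{\rho\le r\}$, and put
\[
u=1+\log\Big(1+\sum|h_i|^2\Big),\qquad M(r)=\max_{B_r}u,\qquad V(r)=\vol B_r .
\]
Other generators give a comparable function $u$. Our main result is the following.

\begin{theorem}\label{main}
Let $g$ be any compatible complete hyperk\"ahler metric on an indecomposable algebraic integrable system of rank $n$. As $r\to\infty$,
\[
\begin{array}{lll}
V(r)\asymp r^{2n}, & M(r)\asymp\log r &\quad\text{in type 4},\\[2pt]
V(r)\asymp r^{4n/3},\quad & M(r)\asymp r^{2/3} &\quad\text{in type 5},\\[2pt]
V(r)\asymp r^{n}, & M(r)\asymp r &\quad\text{in type 6}.
\end{array}
\]
\end{theorem}

\begin{remark}
Indecomposability cannot be dropped. The product of an ALG and an ALH space has $n=2$ and $V(r)\asymp r^3$. Without it, poles need not even affect the volume. For an elliptic curve $A$, take $(\C^\times)^2\times A^2$ with
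\[
\omega_+=d(\log z_1+z_2)\wedge dw_1+d\log z_2\wedge dw_2 .
\]
This system has arcs of type 4, and also a complete flat metric with $V(r)\asymp r^2$.
\end{remark}

From now on the system and the metric $g$ are fixed. We write $A\lesssim A'$ for $A\le CA'$, and $\asymp$ for inequalities both ways. The positive constants $C,c$ never depend on the point or on the parameters $r,s,t,\delta$. Functions on $\B$ are also regarded as functions on $\M$. For such a function $f$, the norm $|df|$ is taken on $\B'$ and the norm $|\nabla f|$ on $\M$.

\section{The Base at Infinity}\label{base}

\subsection{Integrals over the fibers}

Some integrals over the fibers are cohomological, and so behave as they do for the semiflat metric. Part (3) below rests on Hitchin's description of the special K\"ahler metric as an $L^2$ metric \cite{Hitchin}. Let $\mu_b$ be the Haar probability measure of $\M_b$.

\begin{lemma}\label{fiber}
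\begin{enumerate}
\item Up to a constant factor, $\vol_g=\int_{\B'}\mu_b\,d\vol(b)$.
\item For $\xi\in T_b^*\B'$ we have $\int|\pi^*\xi|_g^2\,d\mu_b\asymp|\xi|^2$. In particular, if $h$ is holomorphic near a point of $\B$, then $|dh|$ is bounded near that point.
\item For fixed $b_0\in\B'$ we have $\min_{\M_b}\rho\lesssim1+\operatorname{dist}(b_0,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class of $\omega_3|_{\M_b}$ and the polarization are flat and positive. Their relative eigenvalues are determined by intersection numbers, so the two classes are uniformly comparable.

In suitable flat fiber coordinates $w_i$, the form $\omega_+$ is $\sum da_i\wedge dw_i$ plus a form pulled back from the base. The fiber has Euclidean volume proportional to $\det\im\tau$, and $\vol_g$ is proportional to $(\omega_+\wedge\overline\omega_+)^n$. This gives (1).

The $\omega_+$-dual of a $(1,0)$-covector $\pi^*\xi$ is a translation invariant vertical field $\zeta$, with $|\zeta|_g\asymp|\pi^*\xi|_g$. The Haar average of $\omega_3(\zeta,\overline\zeta)$ depends only on the class of $\omega_3|_{\M_b}$. This gives (2).

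Let $v^h$ be the lift of $v\in T_b\B'$ orthogonal to the fiber. Then $|v^h|_g\asymp|dZ(v)|_g$ pointwise, and $\int_{\M_b}|dZ(v)|_g^2\,\omega_3^n\asymp|v|^2$, this being a Hodge norm. The derivative of $b\mapsto\int_{\M_b}\rho\,\omega_3^n$ along $v$ is $\int_{\M_b}d\rho(v^h)\,\omega_3^n=O(|v|)$. This gives (3).
\end{proof}

\subsection{Local models}

Let $\widetilde\B\to\B'$ be the finite Galois cover, with group $G$, that trivializes $\Gamma/3\Gamma$. Choose a smooth projective $G$-equivariant compactification $Y$ of $\widetilde\B$, with simple normal crossing boundary $D=\sum D_j$, which maps to the closure of $\B$ in $\mathbb P^N$. Let $H$ be the pullback of the hyperplane at infinity. Its components are said to be \emph{at infinity}.

For an effective divisor $A$ supported on $D$, put $\lambda_A=-\log\|s_A\|\ge0$, where $s_A$ is its canonical section. Put $\ell=2+\lambda_D$, and note that $u\asymp1+\lambda_H$. Let $|\cdot|_Y$ and $|\cdot|_{\log}$ be Hermitian norms on $TY$ and $TY(-\log D)$. We make all auxiliary choices $G$-invariantly, so that the resulting functions and norms descend to $\B'$.

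A \emph{chart} is a sufficiently small polydisc centered at a point of $Y$, in which $D=\{z_1\cdots z_k=0\}$. Put $x_j=-\log|z_j|$. The local monodromies are unipotent. By the nilpotent orbit theorem and the regularity of the Gauss-Manin connection \cite{Schmid}, the basis in \eqref{periods} can be chosen so that $da$ is single-valued and meromorphic, and
\begin{equation}\label{model}
\tau=-i\sum N_j\log z_j+\tau_0,\qquad \im\tau\asymp1+N(x),\qquad a=a_0+\sum m_j\log z_j .
\end{equation}
Here the $N_j$ are real positive semidefinite matrices, $N(x)=\sum x_jN_j$, $\tau_0$ is holomorphic, $a_0$ is meromorphic and $m_j\in\C^n$. The frame of $\Hb$ in which $dZ$ has components $da$ generates the canonical extension of $\Hb$ to $Y$. The determinant $L$ of this extension is nef (see \cite{Zuo}). By \eqref{model}, flat sections of $\Gamma$ or $\Gamma^*$ have Hodge norm $O(\ell^{1/2})$ on sectors. In particular the flat torus $\M_b$ has diameter $O(\ell^{1/2})$.

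Along a holomorphic disc meeting $D$ only at its center, $a_0$ has a pole of order $p>0$ exactly when $dZ$ has a pole of order $p+1$. By the valuative criterion, the integral closures of the fractional ideals $(1,a_0)$ therefore glue to a $G$-invariant fractional ideal on $Y$. We principalize it by equivariant blowups over $D$, and keep the name $Y$. The ideal becomes $\mathcal O(P)$ for an effective divisor $P=\sum p_jD_j$, the \emph{polar divisor}. In a chart centered off $P$ the map $a_0$ is holomorphic. In a chart centered on $P$,
\begin{equation}\label{pole}
a_0=z^{-p}w(z),\qquad w\text{ holomorphic},\quad w(0)\neq0 .
\end{equation}

Thus $s_P\,dZ$ is a holomorphic map $TY(-\log D)\to\Hb(P)$. Its determinant vanishes on an effective divisor $E$ supported on $D$, the \emph{degeneracy divisor}. Writing $\vol_{\log}$ for the volume form of $|\cdot|_{\log}$, we obtain
\begin{gather}
K_Y+D+L+nP\sim E,\qquad \vol\asymp\det\im\tau\;e^{2n\lambda_P-2\lambda_E}\vol_{\log},\label{canon}\\
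e^{\lambda_P-\lambda_E}|v|_{\log}\lesssim|v|\lesssim\ell^{1/2}e^{\lambda_P}|v|_{\log}.\label{norms}
\end{gather}
Split $E=E_0+E_1$, where $E_0$ consists of the components that dominate prime divisors of $\B$.

\begin{lemma}\label{finite}
If $D_j$ is not at infinity, then $p_j=0$, $m_j=0$ and $D_j$ occurs in $E$. The multiplicity of a component of $E_0$ is at most its ramification index over $\B$. For fixed $k$ and all $s,t\ge1$,
\begin{equation}\label{vols}
\int_{u\le s}\ell^k e^{\lambda_E-2n\lambda_P}\,d\vol\lesssim s^{C},\qquad \vol\{u\le s,\ \ell\ge t\}\lesssim e^{Cs-ct}.
\end{equation}
\end{lemma}

\begin{proof}
Take a small disc transverse to $D_j$ at a general point. Its special K\"ahler area is comparable to the integral of $\omega_+\wedge\overline\omega_+\wedge\omega_3^{n-1}$ over the family above it, which is finite because $\pi$ is proper. So $da$ is square integrable on the disc and has no pole. Compact subsets of $\B$ have finite volume by Lemma \ref{fiber}(1), so $D_j$ occurs in $E$ by \eqref{canon}.

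By Lemma \ref{fiber}(2), the form $\vol$ dominates a smooth volume form near each smooth point of $\B$. This bounds the multiplicities of $E_0$.

In a chart, each variable $x_j$ is now either $O(u)$ or damped by $e^{-\lambda_E}$. This gives the first estimate. The second follows from it, since $\lambda_P\lesssim u$ and $\ell\lesssim u+\lambda_E$.
\end{proof}

\begin{lemma}\label{nef}
The divisor $P$ is nef.
\end{lemma}

\begin{proof}
It suffices to consider an irreducible curve $\Sigma\subset D_j$ with $p_j>0$. The residue of $s_P\,dZ$ along $D_j$ is $-p_jw$. It embeds $\mathcal O(-P)|_{D_j}$ in $\Hb|_{D_j}$ as a subbundle with local frame $w$.

Let $I$ index the components of $D$ containing $\Sigma$. Put $N_I=\sum_{k\in I}N_k$, and let $\tau_I$ be $\tau$ with the terms $\log z_k$, $k\in I$, removed. On $\Sigma$, away from finitely many points, define
\[
h=\begin{cases}w^*N_Iw&\text{if }N_Iw\not\equiv0\text{ on }\Sigma,\\ w^*\im\tau_I\,w&\text{otherwise.}\end{cases}
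\]
This is the leading coefficient of the squared Hodge norm of $w$ when $x_k=s\to\infty$ for all $k\in I$. So it defines a singular metric on $\mathcal O(-P)|_\Sigma$, independent of the chart.

We claim that $\log h$ is subharmonic. This is clear in the first case. In the second, let a prime denote differentiation along $\Sigma$. The residue of $z^p\,d\tau\wedge da=0$ along $D_j$ gives $p_j\tau_I'w=iN_j(w'-\phi w)$ for a scalar function $\phi$. The right side vanishes, since $N_jw\equiv0$. Hence $\tau_I'w=0$, and
\[
\partial h=w^*\im\tau_I\,w',\qquad \partial\overline\partial h=(w')^*\im\tau_I\,w' .
\]
The form $\im\tau_I$ is positive on $\ker N_I$, which contains $w$ and $w'$. The claim follows from the Cauchy-Schwarz inequality.

At the omitted points $h$ grows at most logarithmically, so $\log h$ extends subharmonically to the normalization of $\Sigma$. Therefore $-P\cdot\Sigma\le0$.
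\end{proof}

\subsection{An approximate K\"ahler potential}

The periods $Z$ are defined only up to additive constants, so the usual K\"ahler potential is only local. The next lemma provides a substitute.

\begin{lemma}\label{potential}
There are a smooth function $f\ge2$ and a vector field $X$ on $\B'$ such that, with $\eta=\ell^4e^{\lambda_E}/f$,
\begin{enumerate}
\item $e^{\lambda_P}+\ell^2\lesssim f\lesssim\ell^2e^{\lambda_P}$;
\item $|df(v)|\lesssim|v|+\ell|v|_{\log}$;
\item $\operatorname{dist}(b_0,\cdot)\lesssim f+\ell^C$;
\item $\dv X=2n+O(\eta)$ and $X(\log f)=1+O\big((\log f)^{-2}+\eta\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a sector $\alpha$ of a chart choose a primitive $Z_\alpha=(a,a_D)$ of $dZ$. Put
\[
K_\alpha=\im(\overline a\cdot a_D),\qquad\beta=\tau a-a_D,\qquad\|a\|^2=a^*\im\tau\,a,\qquad\|\beta\|_*^2=\beta^*(\im\tau)^{-1}\beta .
\]
Then $K_\alpha$ depends only on $Z_\alpha$ and the polarization, and $\partial K_\alpha=(\im\tau\,\overline a+\overline\beta/2i)\cdot da$. It follows that
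\begin{equation}\label{Kid}
K_\alpha=\|a\|^2-\im(\overline a\cdot\beta),\qquad\dv\grad K_\alpha=4n,\qquad|\grad K_\alpha|^2=4K_\alpha+\|\beta\|_*^2 .
\end{equation}

Suppose the chart is centered on $P$. We reach a point $z$ from a fixed compact set by moving the variables radially, one at a time. We move first those with $p_j=0$. We move last a variable $z_j$ for which $x_j$ is largest among those with $p_j>0$, so that $x_j\asymp1+\lambda_P$. Integrate $d\beta=(d\tau)a$ along this path, using \eqref{model} and \eqref{pole}. All segments but the last contribute $O(|z_j|e^{\lambda_P}+\ell^2)$. On the last one, at the moving point $z'$, we have $a(z')=(z')^{-p}\big(w(z)+O(|z_j'|)\big)+O(\ell)$. Thus
\[
\beta=\frac{i}{p_j}N_ja+O\big(e^{(1-c)\lambda_P}+\ell^2\big).
\]
In the same way the path has length $O\big(\|a\|+\ell^{1/2}e^{(1-c)\lambda_P}+\ell^2\big)$. We have $\|N_ja\|_*\lesssim\|a\|/x_j$ because $x_jN_j\lesssim\im\tau$, and $e^{\lambda_P}\lesssim\|a\|+\ell$ by \eqref{pole}. Therefore
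\begin{equation}\label{beta}
\|\beta\|_*\lesssim\frac{\|a\|}{1+\lambda_P}+\ell^2,\qquad\operatorname{dist}(b_0,\cdot)\lesssim\|a\|+\ell^C .
\end{equation}
After shrinking the chart, $\lambda_P$ is large and $K_\alpha\ge\frac14\|a\|^2-C\ell^4$. In a chart centered off $P$ both $\|a\|$ and $\|\beta\|_*$ are $O(\ell^2)$, and the same conclusions hold.

Take a finite partition of unity $\chi_\alpha$ on the real oriented blowup of $Y$ along $D$, subordinate to sectors. Then $|d\chi_\alpha(v)|\lesssim|v|_{\log}$. On overlaps $Z_\alpha-Z_{\alpha'}$ is flat, of Hodge norm $O(\ell^{1/2})$, so
\[
|K_\alpha-K_{\alpha'}|\lesssim\ell^{1/2}(\|a\|+\ell^2),\qquad|d(K_\alpha-K_{\alpha'})|\lesssim\ell^{1/2}.
\]
For a large constant $C_1$ set
\[
f^2=\sum\chi_\alpha K_\alpha+C_1\ell^4,\qquad X=\tfrac12\sum\chi_\alpha\grad K_\alpha .
\]
Then $f\asymp\|a\|+\ell^2$, and (1), (2) and (3) follow.

By \eqref{norms} and (1), both $|d\chi_\alpha|$ and $|d\ell|$ are $O(\ell^2e^{\lambda_E}/f)$. This gives the formula for $\dv X$. It also shows that $\grad f^2$ differs from $\grad K_\alpha$ by $O(\ell^3e^{\lambda_E})$, while $2X$ differs from it by $O(\ell^{1/2})$. By \eqref{Kid} and \eqref{beta},
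\[
X(\log f)=1+O\big((1+\lambda_P)^{-2}+\eta\big).
\]
Where $\lambda_P\le\frac12\log f$ we have $f\lesssim\ell^4$ by (1), so $\eta\gtrsim1$. This proves (4).
\end{proof}

\section{Estimates on the Total Space}\label{total}

\subsection{Subharmonic functions}

The metric $g$ is complete and Ricci-flat. We use the standard consequences (see \cite{Cheeger,SC}): volume and Laplacian comparison, the Cheng-Yau gradient estimate, and the mean value, weak Harnack and $L^1$ Poincar\'e inequalities on balls. We also use the Cheeger-Colding cutoff functions, whose Laplacian is $O(\delta^{-2})$ on a ball of radius $\delta$. Summing the Poincar\'e inequality over dyadic radii shows that
\begin{equation}\label{dyadic}
\fint_{B_r}|\nabla h|\lesssim1\ \text{ for all }r\ge1\quad\Longrightarrow\quad\fint_{B_r}|h|\lesssim r .
\end{equation}
The complement of $\pi^{-1}(\B')$ has real codimension at least two. So the Poincar\'e inequality applies to any function smooth on $\pi^{-1}(\B')$ which, with its gradient, is locally integrable on $\M$.

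\begin{lemma}\label{sub}
Fix a subharmonic function $\psi\not\equiv-\infty$ on $\M$. For $r\ge1$ and $0<\delta\le r$,
\begin{gather}
\sup_{B_r}\psi\lesssim(r/\delta)^C\fint_{B_{r+\delta}}\psi^+,\label{mean}\\
\fint_{B_r}|\psi|+r^2\fint_{B_r}\Delta\psi\lesssim(r/\delta)^C\Big(1+\sup_{B_{r+\delta}}\psi^+\Big).\label{harnack}
\end{gather}
\end{lemma}

\begin{proof}
The first estimate is the mean value inequality together with volume comparison. For the second, $\phi=\sup_{B_{r+\delta}}\psi^+-\psi$ is nonnegative and superharmonic on $B_{r+\delta}$. Join a point of $B_{r+\delta/2}$ to $o$ by a minimal geodesic. Cover it by a chain of $O(1+\log(r/\delta))$ well overlapping balls, the one centered at $y$ having radius $(r+\delta-\rho(y))/8$. By the weak Harnack inequality, the mean of $\phi$ on each ball is at most a constant times its infimum there. Following the chain to $o$ bounds $\fint_{B_{r+\delta/2}}|\psi|$. Testing $\Delta\psi$ against cutoff functions on balls of radius $\delta/2$ gives the rest.
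\end{proof}

\begin{lemma}\label{logder}
For $r\ge1$, $0<\delta\le r$ and fixed $k$,
\[
\fint_{B_r}\big(|d\pi|_Y^2+\ell^{-2}|d\pi|_{\log}^2\big)\lesssim(r/\delta)^C\,\frac{M(r+\delta)}{r^2},\qquad\fint_{B_r}\ell^k\lesssim M(r)^k .
\]
\end{lemma}

\begin{proof}
We use the potential of Carlson and Griffiths \cite{CG}. The normalization of $\B$ in $\widetilde\B$ is affine, so it carries regular functions $g_i$ whose ratios embed $Y$ in projective space. For large $C$, the function
\[
\psi=C\sum_{\gamma\in G}\log\sum_i|g_i\circ\gamma|^2-\sum_j\log(1+\lambda_{D_j})
\]
has Levi form $\gtrsim|v|_Y^2+\ell^{-2}|v|^2_{\log}$. It descends to $\B'$ and is at most $Cu$, so it extends to a plurisubharmonic function on $\M$. Now apply \eqref{harnack}. The second estimate follows from \eqref{vols}.
\end{proof}

\subsection{Concentration on the fibers}

Let $\overline\rho(b)=\int\rho\,d\mu_b$. The first part of the next lemma adapts Vigny's observation that a function whose gradient is dominated by a closed positive form has bounded mean oscillation \cite{Vigny}.

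\begin{lemma}\label{conc}
For all $b\in\B'$,
\begin{equation}\label{JN}
\int\exp\big(c\,\ell(b)^{-1/2}|\rho-\overline\rho(b)|\big)\,d\mu_b\le C .
\end{equation}
There is $\kappa>0$ such that, if $\ell(b)\le\kappa t^2$ and $\xi\in T_b^*\B'$, then
\begin{equation}\label{transfer}
\int|\pi^*\xi|\,e^{-\rho/t}\,d\mu_b\lesssim|\xi|\int e^{-\rho/t}\,d\mu_b .
\end{equation}
Finally, with $|d\pi|$ measured in the special K\"ahler metric and $r\ge1$,
\begin{equation}\label{dpi}
\int_{B_r}|d\pi|\lesssim V\big(r+M(r)^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Lift $\rho$ and $\omega_3$ to the universal cover $\C^n$ of $\M_b$, with the flat metric of the polarization. Let $\sigma=C\ell(b)^{1/2}$ bound the flat diameter of $\M_b$. The squared flat gradient of $\rho$ is $O(\operatorname{tr}\omega_3)$, and $\operatorname{tr}\omega_3$ has bounded mean on the torus. Since $\omega_3$ is closed and positive, Lelong's ratio
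\[
s^{2-2n}\int_{B(y,s)}\operatorname{tr}\omega_3
\]
increases with $s$. By periodicity it is $O(s^2)$ for $s\ge\sigma$, so it is $O(\sigma^2)$ for all $s\lesssim\sigma$. The Euclidean Poincar\'e inequality shows that $\rho$ has mean oscillation $O(\sigma)$ on all balls of such radii. Apply the John-Nirenberg inequality on a cube containing a ball of radius $3\sigma$. The normalized Lebesgue measure of this cube pushes forward to a measure $\gtrsim\mu_b$, which gives \eqref{JN}.

If $\ell(b)\le\kappa t^2$ with $\kappa$ small, then \eqref{JN} and Jensen's inequality give
\[
\int e^{-2\rho/t}d\mu_b\lesssim e^{-2\overline\rho/t}\le\Big(\int e^{-\rho/t}d\mu_b\Big)^2 .
\]
So \eqref{transfer} follows from the Cauchy-Schwarz inequality and Lemma \ref{fiber}(2).

For \eqref{dpi} take $t=r+CM(r)^{1/2}$ with $C$ large. By \eqref{transfer}, the fibers with $\ell\le\kappa t^2$ contribute $O(\int_\M e^{-\rho/t})=O(V(t))$. By Lemma \ref{fiber}, the others contribute $O(\vol\{u\le M(r),\,\ell>\kappa t^2\})$, which is bounded by \eqref{vols}.
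\end{proof}

\subsection{A lower bound for the volume}

The following is a quaternionic version of an argument of Chen and Zhu \cite{CZ}. The comparison theorem in its proof is of the kind used in \cite{KLZ}.

\begin{lemma}\label{cln}
For large $r$ we have $V(r)\gtrsim\big(r^2/M(r)\big)^n$.
\end{lemma}

\begin{proof}
Let $I,J,K$ be the complex structures of $g$, with $I$ the given one. We use the operator $\partial\partial_J$ of \cite{AV}. For a real function $\phi$, the $(2,0)$-form $\partial\partial_J\phi$ corresponds to the quadratic form $v\mapsto\sum_q\operatorname{Hess}\phi(qv,qv)$, where $q$ runs over $1,I,J,K$. It is called positive if this form is nonnegative. In the same way $\omega_+$ corresponds to $g$. A product of $n$ positive forms with $\overline\omega_+^n$ is a nonnegative measure, and $\partial\partial_J$ can be integrated by parts in such products.

Let $R$ be the curvature tensor. By the Bianchi identity,
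\[
R(T,v,v,T)+R(T,Iv,Iv,T)=R(T,IT,Iv,v).
\]
The right side changes sign when $v$ is replaced by $Jv$. Hence $\sum_qR(T,qv,qv,T)=0$. The second variation of energy, with fields growing linearly along a minimal geodesic, now gives $\partial\partial_J\rho^2\le C\omega_+$. This holds in the sense of measures, as $\rho^2$ is locally semiconcave. So $\chi=(1-\rho^2/s^2)^+$ satisfies $\partial\partial_J\chi\ge-Cs^{-2}\omega_+$.

The form $\partial\partial_Ju$ is positive because $u$ is plurisubharmonic. It is strictly positive over $\B'$, because $J$ maps vertical vectors to vectors orthogonal to the fiber. Put
\[
S_k=(\partial\partial_Ju)^{k-1}\wedge\omega_+^{n-k}\wedge\overline\omega_+^n,\qquad v_k(s)=\int_{B_s}(\partial\partial_Ju)^k\wedge\omega_+^{n-k}\wedge\overline\omega_+^n .
\]
Then
\[
\tfrac34v_k(s/2)\le\int\chi\,\partial\partial_Ju\wedge S_k=\int(u-M(s))\,\partial\partial_J\chi\wedge S_k\lesssim\frac{M(s)}{s^2}\,v_{k-1}(s).
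\]
Iterate $n$ times, and use $v_n(1)>0$ and $v_0\asymp V$.
\end{proof}

\section{The Four-Dimensional Case}\label{four}

The proof of the theorems now divides according to whether $P+E_1$ is big. In this section we assume that it is.

\begin{lemma}\label{poly}
$M(r)\lesssim\log r$ for $r\ge2$.
\end{lemma}

\begin{proof}
Let $0<\delta\le r$, put $\Lambda=r+r/\delta+M(r+\delta)$, and write $B^{(k)}=B_{r+k\delta/4}$. By Lemma \ref{potential}(2),
\begin{equation}\label{gradf}
|\nabla f|\lesssim|d\pi|+\ell^2\cdot\ell^{-1}|d\pi|_{\log}.
\end{equation}
So Lemma \ref{logder}, \eqref{dpi} and $V(t)\lesssim t^{4n}$ give $\fint_{B^{(3)}}|\nabla f|\lesssim\Lambda^C$. Comparing with the mean of $f$ on $B_1$ by the Poincar\'e inequality, we get $\fint_{B^{(3)}}e^{\lambda_P}\lesssim\fint_{B^{(3)}}f\lesssim\Lambda^C$. By \eqref{vols}, also $\fint_{B^{(3)}}e^{\lambda_E-2n\lambda_P}\lesssim\Lambda^C$. Jensen's inequality yields
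\begin{equation}\label{small}
\fint_{B^{(3)}}(\lambda_P+\lambda_E)\lesssim\log\Lambda .
\end{equation}

The divisor $P+E_1$ descends to a big $\Q$-divisor on $Y/G$. So for some $k$ there is a rational function $h\ne0$ on $\B$ with $\dv(h)+k(P+E_1)\ge H$ on $Y$. It has no pole along any prime divisor of $\B$, hence is regular, and
\[
\log|h|+\lambda_H\le k(\lambda_P+\lambda_E)+C .
\]
By \eqref{small} and \eqref{mean}, $\sup_{B^{(2)}}\log|h|\lesssim(r/\delta)^C\log\Lambda$. By \eqref{harnack}, a bound of the same form holds for the mean of $\big|\log|h|\big|$ on $B^{(1)}$, and hence for the mean of $\lambda_H$. Applying \eqref{mean} to $u$ gives $M(r)\lesssim(r/\delta)^C\log\Lambda$.

Consequently, for $2\le r_0\le r<r+\delta\le2r_0$,
\[
M(r)\le\tfrac12M(r+\delta)+C(r_0/\delta)^{C}\log r_0 .
\]
Choose $q<1$ with $2q^C>1$ and iterate with $\delta_k=(1-q)q^kr_0$. Since $M(2r_0)$ is finite, we obtain $M(r_0)\lesssim\log r_0$.
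\end{proof}

\begin{theorem}\label{type4}
If $P+E_1$ is big, then every arc at infinity has type 4, $M(r)\asymp\log r$ and $V(r)\asymp r^{2n}$.
\end{theorem}

\begin{proof}
Suppose a component at infinity had $p_j=0$. An arc through its general point would have $u\asymp s$ and length $O(s^{3/2})$. By Lemma \ref{fiber}(3) this would give $M(r)\gtrsim r^{2/3}$, contradicting Lemma \ref{poly}. So $P$ and $H$ have the same support, $u\asymp1+\lambda_P$, and every arc at infinity has type 4. Applying Lemma \ref{fiber}(3) to one such arc gives $M(r)\gtrsim\log r$.

Let $\phi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
W(r)=\int_{\B'}\phi(f/r)\,d\vol .
\]
The integrand has compact support in $\B'$, since $f\gtrsim\ell^2$. Now that $M(r)\lesssim\log r$, the estimates \eqref{gradf}, \eqref{dpi} and Lemma \ref{logder} give $\fint_{B_r}|\nabla f|\lesssim1$. By \eqref{dyadic}, $f\le Cr$ on half of $B_r$. With Lemma \ref{cln} this shows that
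\begin{equation}\label{VW}
r^{2n}(\log r)^{-n}\lesssim V(r)\lesssim W(Cr).
\end{equation}

On $\{f\le2r\}$ we have $e^{\lambda_P}\lesssim r$ and $u\lesssim\log r$. So $\int_{f\le2r}\eta\lesssim r^{2n-1}(\log r)^C$ by \eqref{vols}. The identity $\int\dv(\phi(f/r)X)=0$ and Lemma \ref{potential}(4) give
\[
2nW(r)=\big(1+O((\log r)^{-2})\big)\,rW'(r)+O\big(r^{2n-1}(\log r)^C\big).
\]
By \eqref{VW} it follows that $d\log W/d\log r=2n+O((\log r)^{-2})$. The error is integrable in $\log r$. Hence $W(r)\asymp r^{2n}$, and $V(r)\lesssim r^{2n}$.

For the opposite inequality consider the set $\{f\le r,\ \ell\le(\log r)^2\}$. By \eqref{vols} its volume is $\gtrsim r^{2n}$. Let $b$ belong to it. By Lemmas \ref{potential}(3) and \ref{fiber}(3), some $y\in\M_b$ has $\rho(y)\lesssim r$. The matrix expressing the $dh_i$ in the frame $da$ is meromorphic and has full rank off $D$. So each unit covector at $b$ is a combination of the $dh_i$ with coefficients $O(e^{C\ell})$. By the gradient estimate, $|\nabla h_i|\lesssim r^C$ on $B(y,1)$. Thus the vertical fields of flat length one have $g$-length at most $e^{C(\log r)^2}$ there.

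It follows that $B(y,1)$ contains a flat ball of $\M_b$ of radius $e^{-C(\log r)^2}$. Its Haar measure has a lower bound of the same form, so \eqref{JN} forces $|\rho(y)-\overline\rho(b)|\lesssim(\log r)^3$. Hence $\overline\rho(b)\lesssim r$, and $\mu_b(B_{Cr})\ge\frac12$. By Lemma \ref{fiber}(1), $V(Cr)\gtrsim r^{2n}$.
\end{proof}

\section{The Five- and Six-Dimensional Cases}\label{log}

We now assume that $P+E_1$ is not big. This is where indecomposability is used.

\subsection{A minimal model of the base}

We need the following result \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}. Let $(\widehat Y,\Theta)$ be a projective klt pair with $\Theta$ big and $K+\Theta$ pseudo-effective. Then it has a $\Q$-factorial log terminal model, on which $K+\Theta$ is semiample. If $K+\Theta$ is big, it also has a log canonical model. Our terminology is that of \cite{KM}.

Let $\widehat Y=Y/G$, which is $\Q$-factorial and birational to $\B$. We keep the names $P,E_i,H,L$ for the descended $\Q$-divisors, and let $\widehat D$ be the reduced boundary. Since $K_{\widehat Y}+\widehat D$ pulls back to $K_Y+D$, the pair $(\widehat Y,\widehat D)$ is log canonical and the linear equivalence in \eqref{canon} descends. Call a point of $\widehat D$ \emph{good} if it lies outside $P+E_1$, its preimages are smooth points of $D$, and either it is at infinity or $\widehat Y\dashrightarrow\B$ is a local isomorphism there.

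\begin{theorem}\label{mmp}
If $P+E_1$ is not big, then:
\begin{enumerate}
\item $P=0$;
\item a plurisubharmonic function $\psi$ on $\B'$ is constant if $e^\psi$ is continuous and $\psi\lesssim\log\ell$ near each good point;
\item the generators $h_i$ can be chosen so that $|du|\lesssim1$ on $\B'$.
\end{enumerate}
\end{theorem}

\begin{proof}
For small rational $\epsilon>0$, Lemma \ref{finite} shows that $\Theta_0=\widehat D-E_0-\epsilon E_1-\epsilon H$ has coefficients in $[0,1)$. So $(\widehat Y,\Theta_0)$ is klt. By Lemma \ref{nef}, the divisor $\epsilon H+L+(n+1)P$ is nef and big. It is therefore $\Q$-linearly equivalent to some $\Theta_1\ge0$ such that $\Theta=\Theta_0+\Theta_1$ is still klt. The boundary $\Theta$ is big, and by \eqref{canon}
\[
K_{\widehat Y}+\Theta\sim_\Q Q,\qquad Q=P+(1-\epsilon)E_1 .
\]
Let $\widehat Y\dashrightarrow Y'$ be a log terminal model. It extracts no divisors and contracts only components of $Q$. The transform $Q'$ of $Q$ is semiample and defines a morphism $Y'\to S$ with connected fibers. Since $Q$ is not big, the general fiber $Y'_s$ has positive dimension. It is disjoint from $Q'$, which is effective and numerically trivial on it.

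Outside a subset of codimension two, $Y'$ is an open subset of $\widehat Y$ in which every point of $\widehat D$ off $Q$ is good. General complete intersection curves in $Y'_s$ avoid this subset. So two general points of $Y_s'$ lie on a complete curve in $\widehat Y$ that meets $\widehat D$ only at good points. On such a curve, a subharmonic function with an upper bound $C\log\ell$ at the punctures extends across them and is constant. Hence a function as in (2) is constant on $Y_s'$. For this it need only be defined over a neighborhood of $s$.

Apply this to $\log|dh|$, where $h$ is a regular function near $s\in S$. It is bounded above near good points, by \eqref{norms} at infinity and by Lemma \ref{fiber}(2) elsewhere. So $|dh|$ is constant along the general fibers. By \eqref{bochner}, $\nabla_v\,dh=0$ for all $v$ tangent to the fibers. The tensor $\nabla dh$ is symmetric. So for a holomorphic field $v$ tangent to the fibers and any $v'$,
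\[
dh(\nabla_{v'}v)=-(\nabla_{v'}dh)(v)=0 .
\]
Thus the tangent spaces of the fibers form a nonzero parallel subbundle over a Zariski open subset of $\B'$. By indecomposability $S$ is a point, which proves (2).

Moreover $Q'=0$, so exactly the components of $Q$ are contracted. On a common resolution of $\widehat Y$ and $Y'$, the pullback of $P$ is nef, effective and exceptional over $Y'$. It vanishes by the negativity lemma \cite[Lemma 3.39]{KM}. This proves (1).

Let $\Theta'$ and $H'$ be the transforms of $\Theta$ and $H$. For small $\epsilon'>0$ the pair $(Y',\Theta'+\epsilon'H')$ is klt, and its log canonical class $\epsilon'H'$ is big. Let $Y''$ be its log canonical model, on which the transform $H''$ is ample. The prime divisors of $Y'$ outside $H'$ are exactly those of $\B$. Hence the affine variety $Y''\setminus H''$ has coordinate ring $\bigcup_kH^0(Y',kH')=\C[\B]$. So $Y''$ is a normal compactification of $\B$, whose boundary components are components of $H$ not in $E$.

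Take for $1,h_1,\dots,h_N$ a basis of sections of a very ample multiple of $H''$. By \eqref{bochner}, $\log|dh_i|^2-u$ is quasi-plurisubharmonic with respect to the Fubini-Study form. It is bounded above near the general point of every prime divisor of $Y''$, again by \eqref{norms} and Lemma \ref{fiber}(2). Since $Y''$ is normal, this function extends to $Y''$ and is bounded above. This proves (3).
\end{proof}

From now on $u$ is as in (3). It is comparable to the previous $u$, so we may keep $Y$ and all earlier estimates. By (3), every arc at infinity has length $\gtrsim s$. In particular $m_j\ne0$ for each $D_j$ at infinity.

\subsection{The residues}

\begin{lemma}\label{pure}
If $N_jm_j=0$ for one component at infinity, then the same holds for all of them.
\end{lemma}

\begin{proof}
We use the following facts \cite{Deligne,Steenbrink,Zucker}. The space $F^2H^2(\M)$ consists of the logarithmic 2-forms on $\M$. These are closed, and along a curve their periods have at most simple poles. Let $\mathbb K$ be the kernel of $H^2(\M)\to H^2(\M_b)$. For a smooth affine curve $\Sigma\subset\widetilde\B$ with a chosen puncture, restriction and residue are morphisms of mixed Hodge structures
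\[
\mathbb K\longrightarrow H^1(\Sigma,\Gamma^*)\longrightarrow(H_{\lim}/NH_{\lim})(-1).
\]
Here $H_{\lim}$ is the limit of $H^1(\M_b)$ and $N$ is the logarithm of the monodromy. We have $W_1H_{\lim}=\ker N$, and $W_0H_{\lim}=NH_{\lim}$ meets $F^1$ trivially.

Let the closure of $\Sigma$ cross $D_j$ transversally at a general point. The residue of $[\omega_+]\in\mathbb K$ is represented by the nonzero vector of $F^1H_{\lim}$ with components $m_j$. The equation $N_jm_j=0$ says that this residue lies in $F^2\cap W_3$. Morphisms respect Deligne's bigrading, so some $\omega'\in F^2\mathbb K\cap W_3\mathbb K$ has the same residue. Thus $\omega'$ is a logarithmic 2-form vanishing on the fibers. Its periods have the form $dZ\circ\Phi$, for a nonzero holomorphic endomorphism $\Phi$ of $T\B'\cong\Hb$.

Since $\omega'$ is closed, $d\tau\wedge(\Phi\,da)=0$. In the coordinates $a$, this says that the tensor $\sum_l(\partial_k\tau_{il})\Phi_{lm}$ is symmetric in $k,m$. It is symmetric in $i,k$ by \eqref{periods}, so it is totally symmetric. Hence $\Phi\oplus\Phi^T$ commutes with the Higgs field $d\tau$ of $\Hb\oplus\Hb^*$. The Hodge metric has nonpositive curvature on the kernel of the Higgs field of any variation of Hodge structure \cite{Schmid,Zuo}. Applied to the endomorphism bundle, this shows that $\Phi$ satisfies \eqref{bochner}.

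Pointwise on $\M$ we have $|\pi^*(\Phi^T\xi)|\lesssim|\omega'|\,|\pi^*\xi|$. By Lemma \ref{fiber}(2), $|\Phi|$ is therefore locally bounded on $\B$. Near a good point at infinity, $dZ$ is invertible in logarithmic frames and $dZ\circ\Phi$ is logarithmic. So the matrix of $\Phi$ is bounded there, and $|\Phi|\lesssim\ell^{1/2}$. By Theorem \ref{mmp}(2), $|\Phi|$ is constant. Then $\Phi$ is parallel by \eqref{bochner}, and it is a nonzero scalar by indecomposability.

The residues of $\omega_+$ are therefore multiples of those of $\omega'$. They all lie in $W_3$, which is the assertion.
\end{proof}

In a chart, the coefficient of $d\log z_i\wedge d\log z_j$ in $d\tau\wedge da=0$ gives
\begin{equation}\label{sym}
N_im_j=N_jm_i .
\end{equation}
Put $m(x)=\sum x_jm_j$ and $\F(x)=m(x)^*N(x)m(x)$. By \eqref{sym}, the trilinear form $m(x)^*N(x')m(x'')$ is symmetric and real, and it involves only the variables at infinity. On an arc along which $z_j$ vanishes to order $x_j$, the squared speed in the parameter $s$ is
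\begin{equation}\label{speed}
s\,\F(x)+O(1).
\end{equation}

\begin{lemma}\label{cases}
One of the following holds.
\begin{enumerate}
\item Every arc at infinity has type 5, $1+\F(x)\asymp u^3$ in each chart, and $\vol\{u\le s\}\lesssim s^{2n}$.
\item Every arc at infinity has type 6, and $\vol\{u\le s\}\lesssim s^{n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a chart, let $k'\le n$ be the number of components of $D$ not in $E$. They are at infinity, and the other variables are exponentially damped in \eqref{canon}. So if $N(x)$ always has rank at most $d$, the chart contributes $O(s^{k'+d})$ to $\vol\{u\le s\}$. This is always $O(s^{2n})$.

Suppose $N_jm_j\ne0$ for all components at infinity. Let $x\ge0$ have $x_j>0$ for such a component. If $\F(x)=0$, then $N_jm(x)=0$, so $N(x)m_j=0$ by \eqref{sym}. This forces $N_jm_j=0$, a contradiction. Hence $\F(x)>0$, and (1) follows by homogeneity and \eqref{speed}.

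Otherwise $N_jm_j=0$ for all $j$, by Lemma \ref{pure}. Then $m_j^*N_im_j=m_j^*N_jm_i=0$, so $N_im_j=0$ for all $i,j$. Thus $\F=0$, and all arcs at infinity have type 6. At a general point of the intersection of the $k'$ components above, the matrix of $da$ in a logarithmic frame is invertible and has their $m_j$ among its columns. These $m_j$ are therefore independent, and we may take $d=n-k'$.
\end{proof}

\subsection{Growth of the Hamiltonians}

The bound $|du|\lesssim1$ controls the gradient of $u$ on $\M$ only on average over each fiber. We now turn it into a bound for $u$ on balls.

\begin{lemma}\label{linear}
$M(r)\lesssim r$ for $r\ge1$.
\end{lemma}

\begin{proof}
For large $t$ let $\nu_t$ be the probability measure proportional to $e^{-\rho/t}\vol_g$. By volume comparison the normalizing factor is comparable to $V(t)$, and
\begin{equation}\label{nu}
\nu_t\lesssim(t'/t)^{4n}\nu_{t'}\qquad(t'\ge t).
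\end{equation}
For bounded Lipschitz functions $h$ we have
\begin{equation}\label{cheeger}
\inf_{h_0\in\R}\int|h-h_0|\,d\nu_t\lesssim t\int|\nabla h|\,d\nu_t .
\end{equation}
This follows by the Lyapunov method of \cite{BBCG}. With $\rho_t=(t^2+\rho^2)^{1/2}$, Laplacian comparison gives
\[
\dv\big(e^{-\rho/t}\nabla\rho_t\big)\le e^{-\rho/t}(4n-\rho/t)/\rho_t .
\]
The right side is at most $-ce^{-\rho/t}/t$ outside $B_{8nt}$. Test against $|h-h_0|$, where $h_0$ is the mean of $h$ on $B_{8nt}$, and use the Poincar\'e inequality on that ball.

Apply \eqref{cheeger} to $h=\min((u-s)^+,T)$, where $T=C_2t$ with $C_2$ large and $s+T\le\kappa't^2$ with $\kappa'$ small. On the fibers with $\ell\le\kappa t^2$ we use \eqref{transfer} and $|du|\lesssim1$. The other fibers contribute $O(e^{-ct^2})$, by Lemma \ref{fiber} and \eqref{vols}. We obtain
\begin{equation}\label{step}
\min\big(\nu_t\{u\le s\},\ \nu_t\{u\ge s+T\}\big)\le\nu_t\{s<u<s+T\}+e^{-ct^2}.
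\end{equation}

Let $s_t$ be a median of $u$ for $\nu_t$. Below $s_t$, and within the range of \eqref{step}, the quantity $\nu_t\{u\le s\}-e^{-ct^2}$ at least doubles when $s$ increases by $T$. At $s=M(1)$ it is $\gtrsim t^{-4n}$. Hence $s_t\lesssim t\log t$, which is well inside that range. Above $s_t$, the quantity $\nu_t\{u\ge s\}-e^{-ct^2}$ is at least halved at each step. So for some $\kappa''>0$,
\begin{equation}\label{tails}
\nu_t\{|u-s_t|\ge s\}\lesssim e^{-cs/t}\qquad(0\le s\le\kappa''t^2).
\end{equation}
By \eqref{nu} we have $\nu_{2t}\{u\le s_t\}\gtrsim1$. Then \eqref{tails} gives $s_{2t}\le s_t+Ct$, and so $s_t\lesssim t$.

Thus $\nu_t\{u\ge s\}\lesssim e^{-cs/t}$ for $s\le\kappa''t^2$. For larger $s$, use this bound at $t'=(s/\kappa'')^{1/2}$ together with \eqref{nu}. This gives $\nu_t\{u\ge s\}\lesssim s^{2n}e^{-c\sqrt s}$. Therefore $\int u\,d\nu_t\lesssim t$, and \eqref{mean} finishes the proof.
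\end{proof}

\begin{lemma}\label{twothirds}
In type 5, $M(r)\lesssim r^{2/3}$ for $r\ge1$.
\end{lemma}

\begin{proof}
Take a smooth partition of unity $\chi_\alpha$ on $Y$ subordinate to charts, with cubics $\F_\alpha$, and put
\[
f_5=\Big(1+\sum\chi_\alpha\F_\alpha(x)\Big)^{1/2}\asymp u^{3/2}.
\]
Consider a point common to two charts. By \eqref{speed}, the two cubics agree on the face spanned by the components of $D$ through that point. Nearby, the corresponding variables $x_j$ of the two charts differ by $O(1)$, and the other variables are bounded. Hence $\F_\alpha-\F_{\alpha'}=O(u^2)$ where the supports overlap. Next, by the symmetry of the trilinear form,
\[
d\F_\alpha=-3\operatorname{Re}\big(m(x)^*N(x)(da-da_0)\big),
\]
where $a_0$ is holomorphic. The Cauchy-Schwarz inequality for $N(x)\lesssim\im\tau$ gives $|d\F_\alpha(v)|\lesssim\F_\alpha^{1/2}|v|+u^2|v|_Y$. Altogether
\[
|\nabla f_5|\lesssim|d\pi|+u^{1/2}|d\pi|_Y .
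\]
By \eqref{dpi} and Lemmas \ref{logder} and \ref{linear},
\[
\fint_{B_r}|\nabla f_5|\lesssim1+\frac{M(2r)}{r}\lesssim1 .
\]
So $\fint_{B_r}u^{3/2}\lesssim r$ by \eqref{dyadic}, and \eqref{mean} gives the result.
\end{proof}

We can now conclude. Put $d=2n$ in type 5 and $d=n$ in type 6. Since $B_r\subset\{u\le M(r)\}$, Lemmas \ref{cln} and \ref{cases} give
\[
\big(r^2/M(r)\big)^n\lesssim V(r)\lesssim M(r)^d .
\]
In type 5 we have $M(r)\lesssim r^{2/3}$ by Lemma \ref{twothirds}, so $V(r)\asymp r^{4n/3}$ and $M(r)\asymp r^{2/3}$. In type 6 we have $M(r)\lesssim r$ by Lemma \ref{linear}, so $V(r)\asymp r^n$ and $M(r)\asymp r$. Together with Theorem \ref{type4} and Lemma \ref{cases}, this proves Theorems \ref{arcs} and \ref{main}.

\end{document}
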